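\documentclass[11pt,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}

\title{Packing graphs having arbitrary Ore-degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two graphs $H$ and $G$ of sufficiently large order $n$ pack if their Ore-degrees satisfy $(\theta(H)/2+\Lambda)(\theta(G)/2+\Lambda)\le n$, where $\Lambda$ is a fixed power of $\log n$. Thus the Ore-type versions of the Bollob\'as--Eldridge--Catlin conjecture hold up to a polylogarithmic additive term, even with an Ore-degree condition on both graphs. We also prove the exact conjectures unless both graphs contain a clique of nearly the largest possible order.
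\end{abstract}

\maketitle

\section{Notations}

All graphs are finite and simple. We write $N(x)$ and $N[x]$ for the open and closed neighborhoods of $x$, $\deg(x,A)$ for $|N(x)\cap A|$, and $\Delta(G)$ and $\omega(G)$ for the maximum degree and the clique number. The \emph{Ore-degree} $\theta(G)$ is the maximum of $\deg(x)+\deg(y)$ over $xy\in E(G)$, or $0$ if there is no edge.

An injection from a subset of $V(F)$ to $V(K)$ is a \emph{placement} if it maps no edge of $F$ to an edge of $K$. Two graphs of the same order \emph{pack} if some bijection between their vertex sets is a placement. A vertex set is \emph{$\ph$-frugal} if every vertex of the graph has at most $\ph$ neighbors in it. For a real function $g$ we put $g(A)=\sum_{x\in A}g(x)$, and $z_+=\max\{z,0\}$.

Throughout, $n$ is sufficiently large and $L=(\log n)^2$. An event holds \emph{with high probability} (whp) if it fails with probability smaller than every fixed power of $1/n$. We intersect $n^{O(1)}$ such events without comment. The relation $x\ll y$ means that $x\le (y/L)^C$ for a sufficiently large absolute constant $C$. The small parameters chosen by this relation are fixed negative powers of $L$. The constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute.

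\section{Introduction}

Sauer and Spencer~\cite{SS} showed that two graphs of order $n$ pack if the product of their maximum degrees is less than $n/2$. The central conjecture of the area~\cite{BE,C} asserts that the product may be about twice as large.

\begin{conjecture}[Bollob\'as, Eldridge; Catlin]\label{bec}
Graphs $H$ and $G$ of order $n$ pack if $(\Delta(H)+1)(\Delta(G)+1)\le n+1$.
\end{conjecture}

Kostochka and Yu conjectured that $\Delta(H)$ can be replaced here by $\theta(H)/2$; see the survey~\cite{KKY}. Csaba and Nagy-Gy\"orgy~\cite{CN} went one step further.

\begin{conjecture}[Csaba, Nagy-Gy\"orgy]\label{cn}
Graphs $H$ and $G$ of order $n$ pack if $(\lfloor\theta(H)/2\rfloor+1)(\Delta(G)+1)\le n+1$.
\end{conjecture}

They proved this for $\theta(H)\le5$ and large $n$. Kim and Xiang~\cite{KX}, extending a theorem of Kierstead and Kostochka~\cite{KK}, proved it when $G$ is a disjoint union of cliques.

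An asymptotic form of Conjecture~\ref{bec} was announced by Kun in 2009 and proved by Kim and Liu~\cite{KL}. For large $n$ they also proved Conjecture~\ref{bec} when one maximum degree is bounded, as did Lin and Yang~\cite{LY}, and the Kostochka--Yu conjecture when $\theta(H)$ is bounded. Kang, Kim and Zhang~\cite{KKZ} showed that $\Delta(H)\Delta(G)\le(1-\Delta_0^{-1/100})n$ suffices if the smaller maximum degree $\Delta_0$ is large. For arbitrary graphs of unbounded Ore-degree, the best published condition we know is $\theta(H)\Delta(G)<n$, due to Kostochka and Yu~\cite{KY}. It misses Conjecture~\ref{cn} by a factor of two.

Our main result replaces this factor by a polylogarithmic additive term, and it uses the Ore-degree of both graphs.

\begin{theorem}\label{main}
There are constants $C$ and $n_0$ such that the following holds for $n>n_0$ and $\Lambda=(\log n)^C$. Two graphs $H$ and $G$ of order $n$ pack whenever
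\[
\Big(\frac{\theta(H)}2+\Lambda\Big)\Big(\frac{\theta(G)}2+\Lambda\Big)\le n .
\]
\end{theorem}

No constant smaller than $1$ can replace $\Lambda$, because $t$ disjoint copies of $K_{a+1}$ do not pack with a graph containing $K_{t+1}$. In terms of maximum degrees, the theorem has relative error $O(\Lambda/\Delta_0)$ in place of $\Delta_0^{-1/100}$. Kim and Liu asked whether $O(1/\Delta_0)$ is possible; see~\cite{KKZ}.

We also prove a stability version, with no error term in the degree condition. Note that $\omega(H)\le\lfloor\theta(H)/2\rfloor+1$ for every graph $H$.

\begin{theorem}\label{stab}
With $n$ and $\Lambda$ as above, let $H$ and $G$ have order $n$. Put $r=\lfloor\theta(H)/2\rfloor+1$, $s=\lfloor\theta(G)/2\rfloor+1$ and $d=\min\{r,s\}$. If $rs\le n+1$, then $H$ and $G$ pack unless
\[
\omega(H)>(1-\Lambda/d)\,r\qquad\text{and}\qquad\omega(G)>(1-\Lambda/d)\,s .
\]
\end{theorem}

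So in any large counterexample to one of the three conjectures, the graph of smaller Ore-degree has a clique within $\Lambda$ vertices of the largest possible order. We do not settle that remaining case, and our theorems give nothing new when $d$ is much smaller than $\Lambda$.

The paper is organized as follows. Section~\ref{tools} lists standard tools. Section~\ref{array} contains a random matching process that handles the locally sparse part of a graph. Section~\ref{structure} decomposes a graph into such a part and near-cliques. Section~\ref{placing} places a decomposed graph, given a frugal independent set for each near-clique. We use that result twice. In Section~\ref{coloring} we place $H$ into a union of cliques, which gives a frugal coloring of $H$. In Section~\ref{finish} we use this coloring to place $G$ into $H$.

Several ingredients are borrowed. Weights that are martingales were used for packing in~\cite{KKZ}. Equalizing coin flips, the saving from a sparse neighborhood and the decomposition into near-cliques come from the work of Molloy and Reed~\cite{MR}, and frugal colorings from~\cite{HMR}. The final switchings are those of~\cite{SS}. The Ore condition enters through the functions $p_\delta$ of Section~\ref{array}.

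\section{A review of tools for the proof}\label{tools}

We use Freedman's inequality~\cite{Fr} in the following form.

\begin{lemma}\label{freed}
Let $Z_1,Z_2,\dots$ be adapted random variables with $|Z_i|\le R$. If their conditional variances always sum to at most $V$, then whp every partial sum is within $L(\sqrt V+R)$ of the corresponding sum of conditional means. If $Z_i\ge0$ and the conditional means always sum to at most $\mu$, then whp $\sum Z_i\le2\mu+LR$.
\end{lemma}

The corresponding bounds for independent samples also hold for sampling without replacement~\cite{Ho}.

Consider independent uniformly random bijections $D_i\to I_i$, where all the sets are disjoint and have size at least $m$. A \emph{pattern} is a set of pairs, and it \emph{occurs} if the bijections contain all its pairs.

\begin{lemma}\label{lll}
Suppose that some patterns of one or two pairs are called bad, and that for every element the probabilities of the bad patterns involving it sum to at most $1/20$. Then with positive probability no bad pattern occurs. Conditional on this, any pattern of $j$ pairs occurs with probability at most $(4/m)^j$.
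\end{lemma}

\begin{proof}
Joining patterns that share an element gives a negative dependency graph; see~\cite{ES,LS}, and~\cite{HS} for several bijections. Apply the lopsided local lemma with $x_B=2\Pr(B)$. The product of $1-x_B$ over the bad patterns at one element is at least $0.9$, and $0.9^4>1/2$. The usual proof of the local lemma also bounds the conditional probability of a pattern of $j$ pairs by $0.9^{-2j}$ times its unconditional probability. The latter is at most $(3/m)^j$.
\end{proof}

\begin{lemma}\label{flow}
Let $(r_i)$ and $(c_j)$ be nonnegative integers with the same sum $u>0$, let $k_{ij}\ge0$ be integers, and let $0\le\vartheta\le1$. Call $ij$ exceptional if $k_{ij}<(1+\vartheta)r_ic_j/u$. Suppose that for each $i$ the sum of $c_j$ over exceptional $ij$ is at most $\vartheta u/4$, and that for each $j$ the same holds for the sum of $r_i$. Then some integer matrix with entries $0\le m_{ij}\le k_{ij}$ has row sums $r_i$ and column sums $c_j$.
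\end{lemma}

\begin{proof}
By the max-flow min-cut theorem we need $k(I\times J)\ge r(I)+c(J)-u$ for all index sets $I,J$. If the right side is positive, we may assume by symmetry that $c(J)>u/2$. Then
\[
k(I\times J)\ge(1+\vartheta)(1-\vartheta/2)\frac{r(I)c(J)}u\ge\frac{r(I)c(J)}u\ge r(I)+c(J)-u .\qedhere
\]
\end{proof}

\section{Independent transversals of an array}\label{array}

For $|\delta|\le4$ and $0<s\le1$ let
\[
p_\delta(s)=\frac{\int_0^s\exp(\delta z)\,dz}{\int_0^1\exp(\delta z)\,dz},
\qquad \Psi(\delta)=p_\delta'(1)=\frac{\delta}{1-\exp(-\delta)},
\]
where $\Psi(0)=1$. We have $1/20<\Psi(\delta)<4.1$ and $p_\delta(s)=\Theta(s)$. Moreover,
\begin{equation}\label{ode}
\frac{p_\delta'(s)}{p_\delta(s)}=\frac{\Psi(\delta)}{p_{-\delta}(s)},\qquad
\frac1{p_{\delta'}(s)}\le\frac{\exp((\delta+\delta')_+)}{p_{-\delta}(s)} .
\end{equation}
The identity is a direct calculation. The inequality holds because the derivative of $\log p_\delta(s)$ with respect to $\delta$ lies in $[-1,0]$.

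We also need that for $\alpha,\sigma\in[0,2]$ and $\delta=2(\alpha+\sigma-2)$,
\begin{equation}\label{psi}
\Psi(\delta)\ge\alpha\sigma+\frac{(\alpha-1)^2+(\sigma-1)^2}{50}.
\end{equation}
Indeed, $(z\coth z-1)/z^2=\sum_{j\ge1}2/(z^2+\pi^2j^2)$ decreases in $|z|$ and exceeds $0.26$ at $z=2$. Hence
\[
\Psi(\delta)=\frac\delta2+\frac\delta2\coth\frac\delta2\ge\Big(1+\frac\delta4\Big)^2+\frac{\delta^2}{400},
\]
whereas $\alpha\sigma=(1+\delta/4)^2-(\alpha-\sigma)^2/4$.

Consider an $N\times N$ array. A \emph{line} is a row or a column, and a \emph{transversal} is a set of entries meeting every line once. Let $\Gamma$ be a graph on the entries with no edge inside a line, and write $\Gamma(e)$ for the neighborhood of $e$. Every entry $e$ has a \emph{charge} $\delta_e\in[-4,4]$, and we put
\[
\deg^*(e)=\frac1N\sum_{f\in\Gamma(e)}\exp((\delta_e+\delta_f)_+).
\]
Some entries are marked as \emph{spoilt}. A \emph{$\nu$-test of mass $\mu$} is a nonnegative function on the entries whose total is at most $\mu N$ and whose sum on each line is at most $\nu\mu N$.

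\begin{lemma}\label{match}
Let $\nu\ll\zeta\ll1$ and $1/\nu\le N\le n^{O(1)}$. Suppose that every line contains at most $\nu N$ spoilt entries and at most $\nu N$ neighbors of any entry. Suppose also that every entry $e$ satisfies one of the following conditions.
\begin{itemize}
\item[(a)] $\deg^*(e)\le(1-\zeta^7)\Psi(\delta_e)$.
\item[(b)] $\deg^*(e)\le(1+\nu)\Psi(\delta_e)$, $|\delta_e|\le\zeta^2$, and $\Gamma(e)$ contains at least $\zeta N^2$ nonadjacent pairs.
\end{itemize}
Then for any $n^{O(1)}$ given $\nu$-tests there is an independent transversal $M$ without spoilt entries such that $T(M)\le L^2(\mu+\max T)$ for each given test $T$ of mass $\mu$.
\end{lemma}

\begin{proof}
Choose $\nu\ll\gamma\ll\xi\ll\kappa\ll\tau\ll\zeta$ and write $p_e=p_{\delta_e}$. Let $\Gamma^+(e)$ consist of $\Gamma(e)$ and the other entries on the two lines of $e$, so $|\Gamma^+(e)|\le7N$. Let $T_e(f)=\exp((\delta_e+\delta_f)_+)$ for $f\in\Gamma(e)$ and $T_e(f)=0$ otherwise.

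\medskip\noindent\textbf{Step 1: a first random matching.}
Propose every entry independently with probability $2\tau/N$. Accept $e$ if it is proposed, no entry of $\Gamma^+(e)$ is proposed, and an independent coin succeeds. The coin is chosen so that $e$ is accepted with probability exactly $\tau/N$, and so its success probability is at least $1/2$. The set $M_0$ of accepted entries is independent, meets each line at most once, and covers a given line with probability $\tau$.

Put $s_0=1-\tau+2\kappa$. We claim that
\begin{equation}\label{gain}
\Pr(\Gamma(e)\cap M_0=\emptyset)\ge p_e(s_0)=1-\tau\Psi(\delta_e)+O(|\delta_e|\tau^2+\kappa).
\end{equation}
In case (a) the union bound suffices. In case (b), two nonadjacent entries with no common line are both accepted with probability at least $(1-28\tau)(\tau/N)^2$. Only $O(\nu N^2)$ pairs in $\Gamma(e)$ have a common line. The Bonferroni inequality with three terms therefore gives the lower bound
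\[
1-(1+\nu)\tau\Psi(\delta_e)+\zeta\tau^2/2-O(\tau^3),
\]
which implies~\eqref{gain}. Call $e$ \emph{alive} if $\Gamma(e)\cap M_0=\emptyset$ and a further independent coin succeeds, chosen so that $e$ is alive with probability exactly $p_e(s_0)$.

\begin{claim}\label{first}
\emph{(i)} Let $E$ be a set of $O(N)$ entries that meets a line $\ell$ at most once. The event that $\ell$ is covered has covariance $O(\nu)$ with every event determined by $M_0\cap E$.

\emph{(ii)} Let $Z$ be a sum of $O(N)$ variables $Z_i=O(1)$, where $Z_i$ is determined by $M_0\cap E_i$ and a coin of its own. If $|E_i|=O(N)$ and every entry lies in $O(\nu N)$ of the $E_i$, then whp $|Z-\mathbb EZ|\le\gamma^2N$.
\end{claim}

\begin{proof}[Proof of the Claim]
(i) We can condition on the acceptance of $g\in\ell$ by proposing $g$, making its coin succeed and erasing the proposals in $\Gamma^+(g)$. This changes the acceptance of $f\ne g$ only if $f$ was proposed and either $f\in\Gamma^+(g)$ or some $h\in\Gamma^+(f)\cap\Gamma^+(g)$ was proposed. For every entry $h\notin\ell$ we have $|\Gamma^+(h)\cap\ell|\le2\nu N$. So there are $O(\nu N^2)$ relevant pairs $(g,f)$ and $O(\nu N^3)$ relevant triples $(g,h,f)$ with $f\in E$. Averaged over $g\in\ell$, the probability that $M_0\cap E$ changes is therefore $O(\nu)$.

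(ii) By Lemma~\ref{freed} we may average out the coins of the $Z_i$. Let $d(g)$ be the number of sets $E_i$ containing $g$. Reveal the entries one at a time, each with its acceptance coin. At $f$ the conditional expectation of $Z$ changes by $O(z_f)$, with conditional variance $O(z_f^2/N)$, where
\[
z_f=d(f)+\sum_{\substack{g\in\Gamma^+(f)\\ \text{already proposed}}}d(g)+\frac1N\sum_{g\in\Gamma^+(f)}d(g).
\]
Stop if some $E_i$ or $\Gamma^+(f)$ contains more than $L$ proposals; whp this never happens. Until then $z_f=O(L\nu N)$, and the sum of $d(g)$ over the proposed entries is $O(LN)$. Hence $\sum z_f=O(LN^2)$, the total variance is $O(L^2\nu N^2)$, and Lemma~\ref{freed} applies.
\end{proof}

\noindent\textbf{Step 2: one entry at a time.}
Start with $M=M_0$ and $s=s_0$, and call the uncovered lines \emph{remaining}. At any time let $m=rN$ be the number of remaining rows, and let $R$ be the set of entries both of whose lines remain. Put $w(e)=1/p_e(s)$ if $e$ is alive and $w(e)=0$ otherwise. This applies also to entries outside $R$.

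For a line $\ell$, let $X_\ell$ be the sum of $w(e)$ over those $e\in\ell$ whose other line remains. For a row $v$ and a column $x$, let
\[
Y_{vx}=\sum_{(u,y)\in M_0}w(v,y)\,w(u,x).
\]
We maintain the following, for all $\ell,e,v,x$ and all given tests $T$:
\begin{equation}\label{inv}
\begin{aligned}
|X_\ell-m|&\le\gamma m, &\qquad T_e(R)&\le r^2(\Psi(\delta_e)+\gamma)N,\\
Y_{vx}&\ge\tau N/3, & T(R)&\le2r^2\mu N .
\end{aligned}
\end{equation}
By Claim~\ref{first}, whp we initially have $r=1-\tau+O(\gamma^2)$, and the first two bounds hold with $O(\gamma^2)$ in place of $\gamma$. By the same claim, each line has $O(\tau^2N)$ entries that are not alive and whose other line is covered. So initially $Y_{vx}\ge\tau N/2$. The last bound initially holds with $3/2$ in place of $2$.

One move of the process is as follows. The matrix $w/((1+2\gamma)m)$ on $R$ has line sums between $1-3\gamma$ and $1-\gamma/2$. Add a nonnegative matrix of rank one to make it doubly stochastic; the added entries are $O(\gamma/m)$. Divide the sum by $m$ and use it to choose a random entry, together with one of the two summands. If the first summand is chosen, add the entry to $M$ and kill its neighbors. Otherwise call its two lines \emph{wasted}. In both cases these two lines cease to remain. The removed row is uniform among the remaining rows, and the same holds for the column. Finally, decrease $s$ by $(1+\kappa)/N$. We stop when $m=\lceil\xi N\rceil$ or when~\eqref{inv} fails. Throughout, $s\ge r+\kappa/2$.

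By~\eqref{ode} and~\eqref{inv}, a move kills a given alive entry $e$ with probability at most
\[
\frac{T_e(R)}{m^2p_{-\delta_e}(s)}\le\frac{1+20\gamma}{N}\cdot\frac{p_e'(s)}{p_e(s)}
\le1-\frac{p_e(s-(1+\kappa)/N)}{p_e(s)} .
\]
We add an independent coin for each alive entry that raises its probability of being killed to exactly the right side. Thus every $w(e)$ is a martingale.

We show that whp~\eqref{inv} never fails. Let $B$ denote quantities of size $(\kappa\xi)^{-O(1)}$.
\begin{itemize}
\item Since $\Gamma$ has no edge inside a line, the probability that a move both kills $e$ and removes a given line of $e$ is at most $B/N^2$.
\item An entry of $R$ stays in $R$ with probability within $B/N^2$ of $(1-1/m)^2$.
\item By the union bound, the expectation of a product $w(e)w(f)$ decreases by at most $B/N^2$ in a move.
\end{itemize}
So, up to a drift of $B/N^2$ per move, $X_\ell/m$, $T_e(R)/(r^2N)$ and $T(R)/(r^2\mu N)$ are martingales and $Y_{vx}/N$ is a submartingale. Each has expected absolute change at most $B/N$ per move. Whp the coins never kill more than $L$ entries of a line in one move, and we may truncate the increments accordingly. Each increment is then at most $BL\nu$. By Lemma~\ref{freed}, whp the deviations are at most $BL^2\sqrt\nu<\gamma^2$, as required.

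The conditional mean increase of $T(M)$ in a move is $O(T(R)/(sm^2))=O(\mu/m)$. Including Step~1, whp $T(M)=O(L(\mu+\max T))$. At the end every sum $Y_{vx}$ has $\Omega(\tau\kappa^2N)$ nonzero terms, and hence at least $2\kappa^3N$.

\medskip\noindent\textbf{Step 3: switchings.}
Delete the spoilt entries from $M$, and let $W$ be the set of lines that $M$ now misses. Fix in advance a function $g$ from the lines to $[0,\nu]$ with total $O(1)$. Then whp
\begin{equation}\label{left}
g(W)=O(\xi).
\end{equation}
Indeed, the rows remaining after Step~2 form a uniformly random subset of those remaining after Step~1, and so do the columns. The conditional means of the contributions of wasted lines and spoilt entries sum to at most $B(\gamma+\nu)$. We use~\eqref{left} for $g=1/N$, for $g(\ell')=T(\ell')/(\mu N)$, and for the functions $g_\ell$, where $N^2g_\ell(\ell')$ is the number of edges between the lines $\ell$ and $\ell'$.

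Pair the rows of $W$ with its columns. For each pair $(v,x)$ in turn, choose an entry $(u,y)\in M_0\cap M$ uniformly among those for which $(v,y)$ and $(u,x)$ are alive, unspoilt, nonadjacent to each other, and nonadjacent to all entries inserted so far in this step. Replace $(u,y)$ by these two entries.

We claim that whp there are always at least $\kappa^3N$ choices. Start from the $2\kappa^3N$ nonzero terms of $Y_{vx}$. Spoilt new entries exclude at most $2\nu N$ of them, and $O(\xi N)$ entries of $M_0$ leave $M$. At most $\nu N^2$ entries $(u,y)$ make $(v,y)$ adjacent to $(u,x)$, and whp $O(\nu N+L)$ of these were proposed in Step~1. Finally fix a line $\ell$. While the claim holds, the switching for $(v',x')$ inserts entries that have at most $(g_\ell(v')+g_\ell(x'))N/\kappa^3$ neighbors in $\ell$ in expectation, and never more than $2\nu N$. By~\eqref{left} and Lemma~\ref{freed}, whp the total is $O(\xi N/\kappa^3)$. This proves the claim.

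In the same way, whp this step increases $T(M)$ by $O(\xi\mu/\kappa^3+L\max T)$. The final set $M$ is the required transversal.
\end{proof}

\section{Structural properties of graphs with a given Ore-degree}\label{structure}

In this section and the next, $\ph=L^{O(1)}$ is a positive integer and
\begin{equation}\label{scale}
1/\lambda\ll\nu\ll\zeta\ll\eps\ll\eta\ll1/\ph .
\end{equation}

\begin{definition}\label{dec}
Let $b\ge\lambda$. A \emph{$(b,\ph)$-decomposition} of a graph $F$ consists of a partition $V(F)=S_0\cup Q_1\cup\dots\cup Q_q$, partitions $Q_i=D_i\cup X_i$, and a set $P(x)\subset D_i$ of $\ph$ non-neighbors for each $x\in X_i$. The sets $P(x)$ are pairwise disjoint. With $X=\bigcup X_i$ and $P=\bigcup P(x)$, we require the following.
\begin{itemize}
\item[(D1)] $\theta(F)\le2b+O(\nu b)$.
\item[(D2)] $|Q_i|=b+O(\sqrt\zeta b)$ and $|X_i|=O(\sqrt\zeta b)$. There are $O(\sqrt\zeta b^2)$ edges leaving $Q_i$, and each vertex of $Q_i$ is on $O(\eps b)$ of them.
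\item[(D3)] Each $x\in S_0$ has $\Omega(\eps b)$ non-neighbors in every $Q_i$. Moreover, $\deg(x)\ge b+\Omega(\zeta b)$, or $\deg(x,V(F)-S_0)=\Omega(b)$, or $N(x)$ spans at most $b^2/2-\Omega(\zeta b^2)$ edges.
\item[(D4)] Every vertex $x$ satisfies $\deg(x,X\cup P)\le O(\eps\ph)\deg(x,V(F)-S_0)+O(\nu b)$.
\end{itemize}
\end{definition}

We call the $D_i$ \emph{blocks} and the members of $P(x)$ \emph{partners} of $x$, and we put $S=S_0\cup X$. All graphs in this section and the next have order $n^{O(1)}$.

\begin{lemma}\label{exist}
Let $b\ge\lambda$, $\theta(F)\le2b$ and $(1-1/\lambda)b\le b'\le b$. Suppose that
\begin{itemize}
\item[(i)] $\theta(F)\le2b'-2\lambda$, or
\item[(ii)] $\ph=1$, $b-b'\ge1$ and $\omega(F)\le b-\lambda(b-b')$.
\end{itemize}
Then $F$ has a $(b,\ph)$-decomposition in which every block has size at most $b'$.
\end{lemma}

\begin{proof}
Call $x$ \emph{dense} if $\deg(x)\le(1+\zeta)b$ and $N(x)$ spans at least $(1-\zeta)b^2/2$ edges. Then $\deg(x)\ge(1-\zeta)b$, so the neighbors of $x$ have degree at most $(1+\zeta)b$. Hence $O(\zeta b^2)$ edges leave $N(x)$, and $O(\zeta b^2)$ edges are missing inside it. It follows that
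\[
Q(x)=\{y:\deg(y,N(x))\ge(1-\eps)b\}
\]
differs from $N(x)$ in $O(\zeta b/\eps)\le\sqrt\zeta b$ vertices. Each $y\in Q(x)$ has a neighbor in $Q(x)$, so $\deg(y)\le(1+\eps)b$. Thus $y$ has $O(\eps b)$ neighbors outside $Q(x)$ and $O(\eps b)$ non-neighbors inside it. A vertex outside $Q(x)$ has at least $\eps b/2$ non-neighbors in $Q(x)$.

Let $Q_1,\dots,Q_q$ be a maximal family of pairwise disjoint sets of this form, and let $S_0$ be the rest. If $x$ is dense, then $Q(x)$ meets some $Q_i$. The neighborhood of a common vertex shows that $\deg(x,Q_i)\ge b/2$. This gives (D3) and the statements about $Q_i$ in (D2).

If $|Q_i|\le b'$, put $X_i=\emptyset$. Otherwise let $m=|Q_i|-\lfloor b'\rfloor=O(\sqrt\zeta b)$. Take a maximal family of disjoint stars with $\ph$ leaves in the complement of $F[Q_i]$, and let $W$ be its vertex set. We claim that $|W|=\Omega(m/\eps)$.

If (ii) holds and $m<6(b-b')$, the claim follows because $Q_i-W$ is a clique. In all other cases, a vertex of $Q_i$ of degree at most $\theta(F)/2$ has at least $m/2+\ph-1$ non-neighbors in $Q_i$. If such a vertex is outside $W$, at least $m/2$ of them are in $W$. The vertices of larger degree are independent, so $Q_i$ contains $O(\eps b)$ of them. Hence either $|W|\ge b/4$, or $(b/2)(m/2)\le|W|\cdot O(\eps b)$. The claim follows.

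Choose $m$ of the stars uniformly at random. Let $X_i$ consist of their centers, with the leaves as partners. Each star is chosen with probability $O(\eps\ph)$, so (D4) holds whp.
\end{proof}

A vertex $x\in S$ is \emph{heavy} for $D_i$ if $\deg(x,D_i)\ge\eta b$. A vertex is heavy for at most $3/\eta$ blocks, and a vertex of $X_i$ can be heavy only for $D_i$. By (D2), the number $h_i$ of vertices of $S_0$ that are heavy for $D_i$ is $O(\sqrt\zeta b/\eta)$. We now give partners to these vertices as well.

\begin{lemma}\label{partners}
Every $x\in S_0$ can be given $\ph$ non-neighbors as partners in each block for which it is heavy, so that all partner sets remain disjoint, partners of the same vertex in different blocks are nonadjacent, and \emph{(D4)} holds for the enlarged set $P$. For each of $n^{O(1)}$ given sets $Y$, we may also require that the number of new partners in $Y$ is at most
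\[
O(\ph/\eps)\sum_ih_i|Y\cap Q_i|/b+L .
\]
\end{lemma}

\begin{proof}
Choose the partners one at a time. A partner of $x$ in $D_i$ is chosen uniformly among the unused non-neighbors of $x$ that have at most $\eps^2b$ neighbors outside $Q_i$ and are nonadjacent to the earlier partners of $x$ in other blocks. By (D2), these restrictions exclude
\[
O(\ph\sqrt\zeta/\eta+\sqrt\zeta/\eps^2+\ph\eps^2/\eta)\,b
\]
non-neighbors in $Q_i$. By (D3), $\Omega(\eps b)$ choices remain. Lemma~\ref{freed} gives the bound for $Y$. Taking $Y$ to be a neighborhood gives (D4).
\end{proof}

We call the resulting decomposition \emph{completed}, and write $P(x)$ for the set of all partners of $x\in S$.

\section{Placing a decomposed graph}\label{placing}

Let $F$ have a completed $(b,\ph)$-decomposition, and let $K$ be another graph. Suppose that we are given the following data.
\begin{itemize}
\item A set $A\subset V(K)$ of size $N=tb\ge|S|$, where $t\ge\nu^{-3}$. We assume that $\theta(K[A])\le2t+O(\nu t)$ and that every vertex of $K$ has at most $3t$ neighbors in $A$.
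\item Disjoint $\ph$-frugal independent sets $J_1,\dots,J_q\subset V(K)-A$, possibly empty.
\item A set $\mathcal F\subset V(K)\times V(F)$ of forbidden pairs. Call $(u,x)\in A\times S$ \emph{spoilt} if $\mathcal F$ meets $N[u]\times(\{x\}\cup P(x))$. We assume that each $u$ and each $x$ lies in at most $\nu N$ spoilt pairs.
\item A family $\mathcal Y$ of $n^{O(1)}$ subsets of $V(F)$, each of size at most $3b$.
\end{itemize}

\begin{proposition}\label{place}
There is a placement $f_0:S\to A$ with the following property. Let $I_1,\dots,I_q$ be disjoint $\ph$-frugal independent subsets of $V(K)-f_0(S)$ with $|I_i|=|D_i|$, such that
\begin{itemize}
\item[(1)] $N(f_0(x))\cap I_i\subset J_i$ whenever $x$ is heavy for $D_i$;
\item[(2)] every element of $I_i\cup D_i$ lies in at most $\eta b$ pairs of $\mathcal F\cap(I_i\times D_i)$.
\end{itemize}
Then $f_0$ extends to a placement $f$ of all of $F$ that uses no forbidden pair, maps each $D_i$ onto $I_i$, and satisfies $|f(Y)\cap N[w]|\le\eta^{-2}$ for all $Y\in\mathcal Y$ and $w\in V(K)$.
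\end{proposition}

\begin{proof}
\textbf{Step 1: the array.}
Add isolated dummy vertices to $S$ until it has size $N$, and consider the array $A\times S$. For an entry $(u,x)$ and each block $D_i$ for which $x$ is heavy, fix an injection of $N(u)\cap J_i$ into $P(x)\cap D_i$. The pairs $(w,y)$ of these injections are the \emph{companions} of the entry. Together with $(u,x)$ they form its \emph{bundle}, which has at most $4\ph/\eta$ pairs.

Two pairs $(w,y)$ and $(w',y')$ \emph{clash} if $w=w'$, or if $ww'\in E(K)$ and $yy'\in E(F)$. By the choice of partners, distinct pairs of one bundle do not clash. Join two entries with no common line in $\Gamma$ if their bundles contain clashing pairs. The edge is \emph{ordinary} if the two entries themselves clash, and \emph{extra} otherwise.

Let $\beta_xb$ be the number of neighbors of $x$ in the blocks. We claim that the number of extra edges at $(u,x)$ is at most
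\begin{equation}\label{extra}
(\eta\beta_x+\sqrt\nu)N .
\end{equation}
For a vertex $w$ of $K$ and a vertex $y'$ of $F$, at most $3\ph t$ bundles contain a pair $(w',y')$ with $w'\in N(w)$. So $(u,x)$ clashes with a companion of at most $3\ph t\deg(x,P)$ entries. By (D4), this is $O(\eps\ph^2\beta_x+\ph\nu)N$.

The entry has at most $\ph\beta_x/\eta$ companions. Let $(w,y)$ be one, with $y\in D_i$. The vertex $y$ has $O(\eps b)$ neighbors outside $D_i$, and its neighbors inside $D_i$ cause no edge-to-edge clash because $J_i$ is independent. Also, $w$ occurs in at most $3t(h_i+|X_i|)$ bundles. So $(w,y)$ accounts for $O(\eps\ph N)$ edges, and~\eqref{extra} follows.

The same counting shows that an entry has $O(\ph^3t/\eta^2)$ neighbors with a given second coordinate and $O(b)$ with a given first coordinate. Both bounds are at most $\nu N$.

\medskip\noindent\textbf{Step 2: the charges.}
Put
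\[
\alpha_u=\frac{2\deg(u,A)}{\max\{2t,\theta(K[A])\}},\qquad
\sigma_x=\frac{2\deg_F(x)}{\max\{2b,\theta(F)\}},\qquad
\delta_{(u,x)}=2(\alpha_u+\sigma_x-2).
\]
By the definition of the Ore-degree, the charges at the ends of an ordinary edge have sum at most $0$. The entry $e=(u,x)$ is on $(\alpha_u(\sigma_x-\beta_x)+O(\nu))N$ ordinary edges. By~\eqref{psi} and~\eqref{extra},
\[
\deg^*(e)\le\Psi(\delta_e)-\frac{(\alpha_u-1)^2+(\sigma_x-1)^2}{50}-\alpha_u\beta_x+O(\eta\beta_x+\sqrt\nu).
\]
Considering $\alpha_u\le1/2$ and $\alpha_u>1/2$ separately, we see that always $\deg^*(e)\le\Psi(\delta_e)+O(\sqrt\nu)$. If one of $|\alpha_u-1|$, $|\sigma_x-1|$, $\beta_x$ is at least $\zeta^3$, then $\deg^*(e)\le\Psi(\delta_e)-\Omega(\zeta^6)$.

Suppose that all three are less than $\zeta^3$. Then $x\in S_0$ by (D2), and by (D4) only the last alternative of (D3) is possible. So $Z=N(x)\cap S$ has size $(1+O(\zeta^3))b$ and contains $\Omega(\zeta b^2)$ nonadjacent pairs. Let $z_yb$ be the number of non-neighbors of $y\in Z$ in $Z$. Since $\deg_F(y)\le(1+O(\zeta^3))b$, we have $\beta_y\le z_y+O(\zeta^3)$. The set $(N(u)\cap A)\times Z$ is contained in $\Gamma(e)$. By~\eqref{extra}, each of its entries $(u',y)$ has at least $(z_y/2-O(\zeta^3))N$ non-neighbors in this set. Summing, we find $\Omega(\zeta N^2)$ nonadjacent pairs in $\Gamma(e)$.

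Hence Lemma~\ref{match} applies, with $\nu^{1/3}$ and $\zeta/L$ in place of $\nu$ and $\zeta$.

\medskip\noindent\textbf{Step 3: the tests.}
Call a vertex $y\notin D_i$ \emph{light} for $D_i$ if $\deg(y,D_i)<\eta b$. All vertices of other blocks are light. For $w\in V(K)$ and a block $D_i$, let $T(e)$ be the sum of $\deg(y,D_i)/b$ over the pairs $(w',y)$ in the bundle of $e$ with $w'\in N(w)$ and $y$ light for $D_i$. Then $\max T\le2\eta$. Since $O(\eps b^2)$ edges leave $D_i$, the total of $T$ is $O(\eps\ph N)\le\eta N$.

For $w\in V(K)$ and $Y\in\mathcal Y$, let $T'(e)$ be the number of pairs of the bundle of $e$ in $N[w]\times Y$. Then $\max T'\le4\ph/\eta$, and the total of $T'$ is $O(\ph N)$.

All line sums of these functions are $O(\ph^2t/\eta+b)$. So they are $\nu$-tests of mass $\eta$ and $O(\ph)$, respectively. Lemma~\ref{match} gives a transversal $M$ with
\begin{equation}\label{loads}
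T(M)\le3L^2\eta,\qquad T'(M)\le\eta^{-2}/2
\end{equation}
for all of them. Discard the dummy vertices, and let $f_0$ be the map defined by $M$.

\medskip\noindent\textbf{Step 4: the blocks.}
Let the sets $I_i$ be given. For every companion $(w,y)\in I_i\times D_i$ of an entry of $M$, put $f(y)=w$. This extends $f_0$ to a placement with no forbidden pair. In each $D_i$ at least $b/2$ vertices are unplaced. Map them to the unused vertices of $I_i$ by independent random bijections. A pattern is bad if it is a forbidden pair, a pair clashing with one already fixed, or two clashing pairs in different blocks.

Consider an unused $w\in I_i$. By (1), it is not adjacent to the image of a vertex heavy for $D_i$, since otherwise it would have been used in a companion. It has no neighbor in $I_i$. So by~\eqref{loads} and (2), it lies in $O(L^2\eta b)$ bad single pairs. An unplaced $y\in D_i$ lies in $O(\eps\ph b)+\eta b$ bad single pairs, by frugality and (2). Again by frugality, every element lies in $O(\eps\ph b^2)$ bad patterns of two pairs.

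Thus Lemma~\ref{lll} applies, and every outcome without a bad pattern is a placement of $F$. At most $3b(\ph+1)$ of the possible new pairs lie in $N[w]\times Y$. Conditional on there being no bad pattern, at least $j$ of them occur with probability at most $(48\ph)^j/j!$. Taking $j=\lceil L\ph\rceil$ and using~\eqref{loads} gives the last assertion.
\end{proof}

\section{Frugal colorings with prescribed class sizes}\label{coloring}

From now on we use two sets of parameters as in~\eqref{scale}. The first, $\nu_1,\zeta_1,\eps_1,\eta_1$, belongs to $\ph_1=1$. The second, $\nu_2,\zeta_2,\eps_2,\eta_2$, belongs to $\ph_2=\lceil\eta_1^{-2}\rceil$. We take $1/\lambda\ll\nu_1,\nu_2$. Both theorems will follow from the next statement.

\begin{proposition}\label{general}
Let $a,b\ge\lambda^2$ and $(1-1/\lambda)a\le a'\le a$. Let $H$ and $G$ have order $n\ge(a'+\lambda)(b+\lambda)$, with $\theta(H)\le2a$ and $\theta(G)\le2b-2\lambda$. Suppose that either $\theta(H)\le2a'-2\lambda$, or $a-a'\ge1$ and $\omega(H)\le a-\lambda(a-a')$. Then $H$ and $G$ pack.
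\end{proposition}

Increasing $b$, we may assume that $n=(a'+\lambda)(b+\lambda)=(1+O(1/\lambda))ab$. This section concerns only $H$ and the first set of parameters, and we omit the subscript $1$.

\subsection{Regular subsets of $H$}
Let $V=V(H)$. Fix an $(a,1)$-decomposition of $H$ with blocks of size at most $a'$, as given by Lemma~\ref{exist}. We do not complete it yet. Let $h_i^*$ be the number of vertices of $S_0$ with at least $\eta a/2$ neighbors in $Q_i$, and define a weight function
\[
g=\mathbf 1_{S\cup P}+\sum_i\frac{h_i^*}{a}\,\mathbf 1_{Q_i}.
\]
Then $g(V)=O(|S|/\eta)$.

Regard each $x\in X$ together with its partner as a single item, and every other vertex as an item by itself. Divide the items into $O(b)$ strata: the set $S_0$, the double items of each $Q_i$, and the single items of each $Q_i$. Independently for each stratum, choose a random order and a uniform $z\in[0,1]$. If the stratum has $m$ items, give the $j$th one the label $(j-1+z)/m$. For an interval $I\subset[0,1]$ of length $|I|$, let $V_I$ be the set of vertices whose labels lie in $I$. Always
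\begin{equation}\label{size}
|V_I|=|I|n+O(b).
\end{equation}
For a fixed function $\alpha:V\to[0,1]$, whp every interval $I$ satisfies
\begin{equation}\label{sample}
\big|\alpha(V_I)-|I|\alpha(V)\big|=O\big(L\sqrt{|I|\alpha(V)}+L\big).
\end{equation}
Indeed, given the offsets $z$, we sample without replacement in each stratum. The conditional mean is a sum of independent nonnegative terms, each varying by at most $2$. By monotonicity it suffices to consider $n^{O(1)}$ intervals.

Fix labels for which~\eqref{sample} holds for the following functions:
\begin{itemize}
\item the indicators of $S$, $Q_i$, $X_i$, $Q_i-N(x)$ and $N(x)-Q_i$;
\item the indicators of the intersections of $N(x)$ with $N(y)$, $Q_i$, $V-S_0$ and $X\cup P$, where $y=x$ is allowed;
\item the functions $y\mapsto\deg(y,N(x))/(2a)$ on $N(x)$ and $y\mapsto\deg(y,V-Q_i)/(2a)$ on $Q_i$, extended by zero.
\end{itemize}
For $\lambda^{-1/10}\le\rho\le1$, call $U\subset V$ \emph{$\rho$-regular} if $V_I\subset U\subset V_{I'}$ for two intervals whose lengths are within $\lambda^{1/10}/a$ of $\rho$.

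\subsection{The coloring}

\begin{lemma}\label{color}
Let $U$ be $\rho$-regular, and let $n_1,n_2,\dots$ be positive integers, each at most $b$, with sum $|U|$. Let $\Phi_1,\Phi_2,\dots\subset V$ satisfy
\[
|\Phi_j|\le\sqrt\lambda\,b,\qquad g(\Phi_j)\le\sqrt\lambda\,g(V)/a,
\]
and suppose that every vertex lies in at most $\sqrt\lambda$ of them. Then $U$ can be partitioned into independent sets $U_j$ that are $\ph_2$-frugal in $H$, with $|U_j|=n_j$ and $U_j\cap\Phi_j=\emptyset$.
\end{lemma}

\begin{proof}
Let $F=H[U]$. Each listed function $\alpha$ with $\alpha(V)\le2a$ satisfies $\alpha(U)=\rho\alpha(V)+O(\nu\rho a)$. Hence $F$ inherits a $(\rho a,1)$-decomposition. Its parts are $S_0\cap U$ and the sets $Q_i\cap U$, and a vertex of $X\cap U$ stays outside the blocks exactly when its partner also lies in $U$. For the edge counts in (D2) and (D3), apply the estimate first to the individual degrees and then to their sum.

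Denote the blocks of $F$ by $C_i$ and the set of its other vertices by $S'$. Complete the decomposition by Lemma~\ref{partners}, with the $\Phi_j$ as the given sets.

The size of $C_i$ is the number of items of $Q_i$ that meet $U$, so
\[
|C_i|\le r^*:=\rho a'+3\lambda^{1/10}.
\]
Put $\vartheta=\lambda/(4a)\le\nu$. By~\eqref{size},
\begin{equation}\label{slack}
|U|\ge(\rho a'+\rho\lambda/2)(b+\lambda)\ge(1+\vartheta)r^*(b+\lambda).
\end{equation}
Let $k_{ij}=0$ if $|C_i\cap\Phi_j|>\eta\rho a$, and $k_{ij}=1$ otherwise. For fixed $i$, the sum of $n_j$ over the $j$ with $k_{ij}=0$ is $O(\sqrt\lambda b/\eta)$. For fixed $j$, the same bound holds for the sum of $|C_i|$ over the $i$ with $k_{ij}=0$. Both sums are less than $\vartheta|U|/8$.

Let $K$ be a disjoint union of cliques $Z_j$ of order $2n$, one for each $n_j$. Choose disjoint sets $J_i$, one for each block $C_i$, each containing one vertex of every $Z_j$. The set $A$ will consist of $s_j$ further vertices of each $Z_j$. Put $t_0=\nu^{-4}$.

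\medskip\noindent\emph{Case 1: $|S'|\ge t_0\rho a$.}
Add a row with index $0$ and capacities $k_{0j}=\lceil(1+\vartheta)|S'|n_j/|U|\rceil$. By~\eqref{slack}, Lemma~\ref{flow} gives a matrix $(m_{ij})$ with row sums $|S'|,|C_1|,|C_2|,\dots$ and column sums $n_j$. Put $s_j=m_{0j}$.

\medskip\noindent\emph{Case 2: $|S'|<t_0\rho a$.}
Put $s_j=\lceil2t_0n_j/b\rceil\le n_j$. The matrix will be chosen later.

\medskip
In both cases $N=|A|\ge|S'|$ and $t=N/(\rho a)\ge t_0$. Also $s_j\le(1+O(\nu))t$, because $|U|\ge(1-\nu)\rho ab$. So $A$ is as required in Section~\ref{placing}.

Let $\mathcal F=\bigcup_jZ_j\times(\Phi_j\cap U)$. A vertex of $S'$ lies in $O(t\sqrt\lambda/\eta)\le\nu N$ spoilt pairs. At most $h_i^*$ vertices of $S_0\cap U$ are heavy for $C_i$. So by Lemma~\ref{partners}, a vertex of $A\cap Z_j$ lies in at most
\[
O\Big(\frac{g(\Phi_j)}{\eps\rho}\Big)+L=O\Big(\frac{\sqrt\lambda\,|S|}{\eps\eta\rho a}\Big)+L\le\nu N
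\]
spoilt pairs. Here we used $|S|=O(N/\rho)$, which follows from~\eqref{sample}. Apply Proposition~\ref{place} with $\mathcal Y=\{N_H(z)\cap U:z\in V\}$ to obtain $f_0$.

In Case~2 we now choose the matrix. By~\eqref{slack}, $|U|-|S'|\ge\max\{(1+\vartheta)r^*b,\,|U|/2\}$. So Lemma~\ref{flow} gives $(m_{ij})$ with row sums $|C_i|$ and column sums $n_j-|f_0(S')\cap Z_j|$.

In both cases let $I_i\subset J_i$ consist of the vertices in those $Z_j$ for which $m_{ij}=1$. Condition (1) of Proposition~\ref{place} is trivial. Condition (2) holds by the definition of $k_{ij}$ and because $\sqrt\lambda\le\eta\rho a$. We obtain a placement $f$ of $F$, and the sets $U_j=f^{-1}(Z_j)$ have all the required properties.
\end{proof}

\section{Finishing the proof of the main results}\label{finish}

\begin{proof}[Proof of Proposition~\ref{general}]
We now write $\nu=\nu_2$ and $\eta=\eta_2$, and put $t_0=\nu^{-4}$. By Lemmas~\ref{exist} and~\ref{partners}, $G$ has a completed $(b,\ph_2)$-decomposition with blocks of size at most $b$. From now on $S$ and $D_1,\dots,D_q$ refer to this decomposition. We keep the labels and the weight $g$ on $V=V(H)$. We shall apply Proposition~\ref{place} with $F=G$, $K=H$ and $\mathcal F=\mathcal Y=\emptyset$.

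For $\lambda^{-1/10}\le\rho\le1-t_0b/n$, by~\eqref{size} there is a set $U(\rho)$ of size exactly $\lceil\rho n\rceil$ with
\[
V_{[0,\rho-O(1/a)]}\subset U(\rho)\subset V_{[0,\rho+O(1/a)]}.
\]
This set is $\rho$-regular.

\medskip\noindent\textbf{Case 1: $|S|\ge t_0b$.}
Put $\rho=\max\{1-|S|/n,\lambda^{-1/10}\}$. Apply Lemma~\ref{color} to $U(\rho)$ with empty sets $\Phi_j$ and class sizes $|D_j|$, adding classes of size one if necessary. This gives disjoint $\ph_2$-frugal independent sets $I_j$ with $|I_j|=|D_j|$. Let $A=V-\bigcup I_j$, so that $|A|=|S|=tb$ with $t\ge t_0$.

If $\rho=1-|S|/n$, then~\eqref{sample} gives
\begin{equation}\label{degA}
\deg(v,A)\le\frac ta\deg(v)+O(\nu t)\qquad\text{for all }v\in V.
\end{equation}
Otherwise $t\ge(1-\nu)a$, and~\eqref{degA} is trivial. So $A$ is as required in Section~\ref{placing}. Proposition~\ref{place} with $J_j=I_j$ gives a placement of all of $G$ into $H$.

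\medskip\noindent\textbf{Case 2: $|S|<t_0b$.}
Here we color one half of $H$, then place $S$, and then color what is left.

There are $q=(1+o(1))a$ blocks, each of size $(1+o(1))b$. Call the $\lfloor q/2\rfloor$ blocks with the fewest heavy vertices \emph{late}, and the others \emph{early}. Every vertex is heavy for at most $3/\eta$ blocks, so a late block has $O(t_0b/(\eta a))$ heavy vertices. Let $\rho n$ be the total size of the early blocks, so that $\rho=1/2+o(1)$. By Lemma~\ref{color}, partition $U(\rho)$ into $\ph_2$-frugal independent sets $I_j$ whose sizes are those of the early blocks. Put $J_j=I_j$ for early blocks and $J_j=\emptyset$ for late ones.

Let $A'=V_{[1-2t_0/a,\,1]}$. By~\eqref{sample}, every vertex has at most $5t_0$ neighbors in $A'$, so $\sum_{u\in A'}g(N(u))\le5t_0g(V)$. Obtain $A$ from $A'$ by deleting the at most $5\nu t_0b$ vertices $u$ with $g(N(u))>g(V)/(\nu b)$. Then $t=|A|/b=(2+O(\nu))t_0$, and~\eqref{degA} holds. Let $f_0:S\to A$ be given by Proposition~\ref{place}.

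The set $U=V-U(\rho)-f_0(S)$ is $(1-\rho)$-regular, and its size is the total size of the late blocks. For a late block $D_j$, let $\Phi_j$ be the union of the sets $N_H(f_0(x))$ over all $x$ heavy for $D_j$. Then
\[
|\Phi_j|=O\Big(\frac{t_0}{\eta}\Big)b,\qquad
g(\Phi_j)=O\Big(\frac{t_0}{\eta\nu}\Big)\frac{g(V)}a ,
\]
and every vertex lies in $O(t_0/\eta)$ of these sets. Lemma~\ref{color} therefore partitions $U$ into $\ph_2$-frugal independent sets $I_j$ for the late blocks, with $|I_j|=|D_j|$ and $I_j\cap\Phi_j=\emptyset$. Condition (1) of Proposition~\ref{place} now holds for every block. So $f_0$ extends to a placement of all of $G$ into $H$.
\end{proof}

Choose $C$ so that $\Lambda\ge4\lambda^2$.

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Proposition~\ref{general} with $a=a'=\theta(H)/2+\lambda^2$ and $b=\theta(G)/2+\lambda^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stab}]
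By symmetry we may assume that $\omega(H)\le(1-\Lambda/d)r$. This forces $d>\Lambda\ge4\lambda^2$. Put
\[
a=r,\qquad a'=r-4\lambda r/d,\qquad b=s+\lambda .
\]
Then $1\le a-a'\le a/\lambda$ and $\omega(H)\le a-\lambda(a-a')$. Also $\theta(H)\le2a$ and $\theta(G)\le2b-2\lambda$. Finally,
\[
(a'+\lambda)(b+\lambda)\le\Big(r-\frac{3\lambda r}d\Big)(s+2\lambda)\le rs-\lambda r\le n .
\]
So $H$ and $G$ pack by Proposition~\ref{general}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BE} B.~Bollob\'as and S.~E.~Eldridge, Packings of graphs and applications to computational complexity, \emph{J. Combin. Theory Ser. B} 25 (1978), 105--124.

\bibitem{C} P.~A.~Catlin, \emph{Embedding subgraphs and coloring graphs under extremal degree conditions}, Ph.D. thesis, Ohio State University, 1976.

\bibitem{CN} B.~Csaba and J.~Nagy-Gy\"orgy, Embedding graphs having Ore-degree at most five, arXiv:1707.07216.

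\bibitem{ES} P.~Erd\H os and J.~Spencer, Lopsided Lov\'asz local lemma and Latin transversals, \emph{Discrete Appl. Math.} 30 (1991), 151--154.

\bibitem{Fr} D.~A.~Freedman, On tail probabilities for martingales, \emph{Ann. Probab.} 3 (1975), 100--118.

\bibitem{HS} D.~G.~Harris and A.~Srinivasan, A constructive Lov\'asz local lemma for permutations, \emph{Theory Comput.} 13 (2017), article 17.

\bibitem{HMR} H.~Hind, M.~Molloy and B.~Reed, Colouring a graph frugally, \emph{Combinatorica} 17 (1997), 469--482.

\bibitem{Ho} W.~Hoeffding, Probability inequalities for sums of bounded random variables, \emph{J. Amer. Statist. Assoc.} 58 (1963), 13--30.

\bibitem{KKZ} D.~Y.~Kang, J.~Kim and L.-M.~Zhang, Graph packing and fractional chromatic number, arXiv:2612.33206.

\bibitem{KK} H.~A.~Kierstead and A.~V.~Kostochka, An Ore-type theorem on equitable coloring, \emph{J. Combin. Theory Ser. B} 98 (2008), 226--234.

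\bibitem{KKY} H.~A.~Kierstead, A.~V.~Kostochka and G.~Yu, Extremal graph packing problems: Ore-type versus Dirac-type, in \emph{Surveys in Combinatorics 2009}, Cambridge University Press.

\bibitem{KL} Kim and Liu, preprint on the Bollob\'as--Eldridge--Catlin conjecture; cited as reported in~\cite{KKZ,KX}.

\bibitem{KX} J.~Kim and Z.~Xiang, Prescribing color class sizes under an Ore-type degree condition, arXiv:2612.29071.

\bibitem{KY} A.~V.~Kostochka and G.~Yu, An Ore-type analogue of the Sauer--Spencer theorem, \emph{Graphs Combin.} 23 (2007), 419--424.

\bibitem{LY} J.~Lin and H.~Yang, Packing sufficiently large graphs with one bounded maximum degree, arXiv:2612.05794.

\bibitem{LS} L.~Lu and L.~Sz\'ekely, Using Lov\'asz local lemma in the space of random injections, \emph{Electron. J. Combin.} 14 (2007), R63.

\bibitem{MR} M.~Molloy and B.~Reed, \emph{Graph Colouring and the Probabilistic Method}, Springer, 2002.

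\bibitem{SS} N.~Sauer and J.~Spencer, Edge disjoint placement of graphs, \emph{J. Combin. Theory Ser. B} 25 (1978), 295--302.

\end{thebibliography}

\end{document}
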